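\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\parskip=\medskipamount

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\covol}{\operatorname{covol}}

\begin{document}
\title[Zeros of constant terms and Bianchi groups]
{A characterization of congruence Bianchi groups by the zeros of
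the constant terms of Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be any non-uniform lattice in $\SL(2,\C)$. We count the zeros, up
to height $T$, of the constant terms of its Eisenstein series of all weights
$0<|k|\le T$. We show that there are at least
$c_\Gamma T^2\log T-O(T^2)$ of them, where $c_\Gamma$ depends only on the
number and type of the cusps. Our main result determines the case of equality.
The number of zeros is $c_\Gamma T^2\log T+O(T^2)$ if and only if $\Gamma$ is
arithmetic and has the same Eisenstein series as a congruence group. Thus every
non-arithmetic cusped hyperbolic $3$-manifold has more continuous spectrum than
a congruence manifold with the same number and type of cusps.
\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $K$ be an imaginary quadratic field of class number one. For an integer $k$
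divisible by the number of units, let $\Lambda(s,k)$ be the completed
$L$-function of the Hecke character $(z)\mapsto(z/|z|)^{-k}$. The Eisenstein
series of weight $k$ for $\SL(2,\cO_K)$ gives rise to the function
\begin{equation}\label{0.1}
a^s\Lambda(s,k)+a^{2-s}\Lambda(s-1,k).
\end{equation}
For $k=0$ and $a\ge1$, M\"uller \cite{Mu} identified its zeros with eigenvalues
of the cut-off Laplacian studied in \cite{CV}. In particular the non-real zeros
lie on the line $\Re(s)=1$. For the modular group the corresponding Riemann
hypothesis and the simplicity of the zeros go back to Hejhal \cite{He},
Lagarias and Suzuki \cite{LS}, and Ki \cite{Ki}.

The spectral interpretation in \cite{Mu} is valid for every non-uniform
lattice. So the fact that the zeros lie on a line says nothing about
arithmetic. The purpose of this paper is to show that their number does. For
$|k|\le T$ the function \eqref{0.1} has $\frac2\pi T\log T+O(T)$ zeros up to
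height $T$. We prove that this Riemann--von Mangoldt formula, summed over $k$,
singles out the congruence groups among all lattices.

Let $\Gamma$ be a non-uniform lattice in $G=\SL(2,\C)$ which contains $-\Id$.
For $x,y\in\C^2$ put $[x,y]=x_1y_2-x_2y_1$. For $w\ne0$ and $\ell\in\C$ let
$u_w(\ell)\in G$ be the map $x\mapsto x+\ell[w,x]w$. We call $w$ a
\emph{cusp vector} if
\[L_w=\{\ell\in\C\colon u_w(\ell)\in\Gamma\}\]
is a lattice. Choose cusp vectors $v_1,\dots,v_m$ which represent the cusps of
$\Gamma$ and satisfy $\covol(L_{v_i})=1$, and put $V_i=\Gamma v_i$. The orbit
$V_i$ meets the line $\C v_i$ in $n_i\in\{2,4,6\}$ points. For $k\in\Z$ let
$m_k$ be the number of $i$ with $n_i\mid k$. The scattering matrix $C(k,s)$ of
weight $k$ is the $m_k\times m_k$ matrix, indexed by these $i$, with entries
\begin{equation}\label{0.2}
C_{ij}(k,s)=\frac{\pi}{\sqrt{n_in_j}\,(s-1+|k|/2)}
\sum_{\substack{v\in V_j/L_{v_i}\\ c=[v_i,v]\ne0}}
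\Big(\frac c{|c|}\Big)^{-k}|c|^{-2s},\qquad \Re(s)>2.
\end{equation}
For all other pairs $i,j$ the sum vanishes. The analogue of \eqref{0.1} is
\[\varphi_k(a,s)=\det\big(a^s\Id+a^{2-s}C(k,s)\big).\]
Let $c_0>0$ be the least value of $|c|$ occurring in the sums \eqref{0.2}, and
fix $a>1/c_0$. This means that the horoballs of height $a$ are disjoint. For
$k\neq0$ all zeros of $\varphi_k(a,s)$ are then on the line $\Re(s)=1$ (Lemma
\ref{l1.1}). Counting with multiplicities, put
\[N(T)=\sum_{0<|k|\le T}\#\{t\in[-T,T]\colon\varphi_k(a,1+it)=0\},\qquad
\kappa=\sum_{i=1}^m\frac1{n_i}.\]

\begin{theo}\label{th0.1}
For every non-uniform lattice $\Gamma$ we have
\[N(T)\ge\frac{4\kappa}{\pi}\,T^2\log T-O(T^2).\]
\end{theo}

By a \emph{congruence group} we mean a lattice which, after conjugation,
contains a principal congruence subgroup $\Gamma_K(q)$ of $\SL(2,\cO_K)$ for
some imaginary quadratic field $K$ of arbitrary class number. We say that
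$\Gamma$ is \emph{of congruence type} if it is contained in a congruence group
which has the same orbits as $\Gamma$ on the set of cusp vectors. The
Eisenstein series are sums over these orbits, so they cannot distinguish
$\Gamma$ from the larger group. Our main result is the following.

\begin{theo}\label{th0.2}
Let $\Gamma$ be a non-uniform lattice in $\SL(2,\C)$ containing $-\Id$.
\begin{enumerate}
\item[1)] If $\Gamma$ is of congruence type, then
$N(T)=\frac{4\kappa}{\pi}T^2\log T+O(T^2)$.
\item[2)] If $\Gamma$ is not of congruence type, in particular if $\Gamma$ is
not arithmetic, then
\[\lim_{T\to\infty}\frac1{T^2}\Big(N(T)-\frac{4\kappa}{\pi}T^2\log T\Big)
=\infty.\]
\end{enumerate}
\end{theo}

For example, by Reid's theorem \cite{Rd}, case 2) applies to every hyperbolic
knot in $S^3$ other than the figure-eight knot.

Up to $O(T^2)$, the number $N(T)$ is the total winding number of the scattering
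determinants, which measures the continuous spectrum in the trace formula. Since
the work of Phillips and Sarnak \cite{PS}, \cite{Sa} one expects this
contribution to be small only for arithmetic reasons. The results in this
direction, such as \cite{PS}, \cite{Wo}, \cite{Lu}, use deformations of Fuchsian
groups and concern generic members of a family. Lattices in $\SL(2,\C)$ are
rigid, and we do not know of an earlier result of this kind for any
non-arithmetic lattice in this group. The scattering determinants of congruence
groups were computed in \cite{ES}, \cite{Re}.

For arbitrary lattices the closest earlier work is that of Selberg \cite{Se} and
Kelmer \cite{Ke}. Selberg's density theorem implies that the scattering
determinant of a Fuchsian group has asymptotically at least as many poles as that
of a congruence group with the same number of cusps. Kelmer extended the method
to higher dimensions. In dimension three and weight $0$ it gives two thirds of
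the congruence value. The proof of Theorem \ref{th0.1} uses Selberg's idea of
combining unitarity with the positivity of the Dirichlet coefficients. It is the
sum over $k$ which makes the constant sharp.

We should say what is not proved here. We obtain no rate in Theorem
\ref{th0.2}, 2), and nothing for a single weight. The conjectures of Phillips and
Sarnak suggest that $N(T)$ has order $T^4$ for non-arithmetic $\Gamma$, and this
remains open. On the other hand, the order of magnitude alone should not be
expected to detect congruence type. For the non-congruence kernel of Kubota's
cubic character \cite{Ku}, the constant terms are again given by quotients of
Hecke $L$-functions.

To prove Theorem \ref{th0.2} we read the functional equation of the Eisenstein
series as a Poisson summation formula for the sets $V_i\subset\C^2$. If $N(T)$ is
minimal, this formula shows that, far from the origin, each $V_i$ is a sum of
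plane waves in the cusp directions (Section 2). The positivity of the counting
measure then forces $V_i$ to have a large Fourier coefficient. The unipotent
elements of $\Gamma$ produce many more of them, and unless $\Gamma$ is arithmetic
there are too many for Bessel's inequality (Section 3). This use of unipotents is
modelled on Burger's argument for relative property (T) \cite{Bu}. The algebraic
conclusion resembles the characterization of arithmetic groups by their traces in
\cite{GL}. Section 4 passes from arithmetic groups to congruence groups.

\section{The scattering matrix}

Implied constants may depend on $\Gamma$, on $a$, and on fixed test functions. We
write $e(z)=\exp(2\pi i\Re z)$ and use Lebesgue measure on $\C$ and $\C^2$. For
functions on $\C$ put
\[\hat f(\theta)=\int f(c)e(-\theta c)\,dc,\qquad
\check\eta(c)=\int\eta(\theta)e(\theta c)\,d\theta .\]
The unitary characters of $\C^*$ are $\chi(z)=(z/|z|)^k|z|^{2it}$. We write
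$\chi=(k,t)$, $|\chi|=|k|+|t|$ and $\int d\chi=\sum_k\int dt$. An \emph{orbit}
will be the $\Gamma$-orbit of a cusp vector, that is, a scalar multiple of some
$V_i$.

We use the following standard facts; see \cite{HC}, \cite{La}, \cite{EGM} for the
first and \cite{EM} for the second.
\begin{enumerate}
\item[(E1)] $C(k,s)$ is meromorphic on $\C$, and it is holomorphic and unitary on
$\Re(s)=1$. For $k\ne0$ it has no poles in $\Re(s)\ge1$. For $k=0$ it has
finitely many, and they are simple and lie in $(1,2]$. Away from the poles it is
bounded on $1\le\Re(s)\le3$.
\item[(E2)] For every orbit $V$ there is $d_V>0$ such that
$T^{-4}\sum_{v\in V}\delta_{v/T}\to d_V\,dx$ as $T\to\infty$. The mean of
$\sum_{v\in V}f(gv)$ over $g\in G/\Gamma$ is $d_V\int f$.
\end{enumerate}
Put
\[\tau_k(t)=i\frac d{dt}\log\det C(k,1+it),\qquad
M(T)=\sum_{0<|k|\le T}\int_{-T}^T\tau_k(t)\,dt.\]

\begin{lem}\label{l1.1}
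For $k\ne0$ we have $\tau_k\ge2m_k\log c_0$, and all zeros of $\varphi_k(a,s)$
lie on $\Re(s)=1$. Moreover $2\pi N(T)=M(T)+O(T^2)$.
\end{lem}

\begin{proof}
By \eqref{0.2} and (E1), the matrix $U(s)=c_0^{2s-2}C(k,s)$ is bounded on
$\Re(s)\ge1$ and unitary on the boundary. Hence $\|U\|\le1$ there. Differentiating
this inequality at the boundary shows that the Hermitian matrix
$i(\partial_tU)U^{-1}$ is nonnegative. Its trace is $\tau_k-2m_k\log c_0$.

Let $B(s)=a^{2-2s}C(k,s)$. Then $\|B(s)\|<1$ for $\Re(s)>1$, and
$B(s)^{-1}=B(2-\bar s)^*$. So $\det(\Id+B)$ has no zeros off the line. On the
line the eigenvalues of $B$ move around the unit circle in one direction with
nonzero speed. Therefore the number of zeros with $|t|\le T$ equals
$\frac1{2\pi}\int_{-T}^T(\tau_k+2m_k\log a)\,dt+O(m)$.
\end{proof}

For an orbit $V$ and a cusp vector $w$ define a positive measure on $\C^*$ by
\[\nu_{V,w}=\frac1{\covol(L_w)}
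\sum_{\substack{v\in V/L_w\\ c=[w,v]\ne0}}|c|^{-2}\delta_c .\]
It depends only on $V$ and $\Gamma w$, and it does not change if $L_w$ is replaced
by a sublattice. Fix $0\le\phi\in C_c^\infty((-1,1))$ with
$\sum_{l\in\Z}\phi(\cdot-l)=1$. For $\nu=\nu_{V_j,v_i}$ let
\[D_R(\chi)=\int\phi\big(\log(|c|/R)\big)\,\bar\chi(c)\,d\nu(c).\]

\begin{lem}\label{l1.2}
Let $1\le R\le Y$. Then $D_R(\chi)\ll|\chi|$ for $k\neq0$, and
$\int_{|\chi|\le Y}|D_R|^2d\chi\ll R^2Y^2$. For every orbit $V$, cusp vector $w$
and Schwartz function $f$,
\begin{equation}\label{1.1}
(\nu_{V,w}\times\nu_{V,w})\{|c|\le R,\ |c-c'|\le1\}\ll R^2,\qquad
\int_{|c|\le R}|\nu_{V,w}*f|^2\,dc\ll R^2 .
\end{equation}
\end{lem}

\begin{proof}
Express $D_R$ by Mellin inversion in terms of the series in \eqref{0.2}, and move
the contour to $\Re(s)=1$. By unitarity the series is $O(|\chi|)$ on this line.
So $D_R(\chi)\ll1+|\chi|$, except that for $k=0$ the poles add
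$O(R^2(1+|t|)^{-2})$. Hence $\int_{|\chi|\le R}|D_R|^2\ll R^4$.

Let $\operatorname{dist}$ be the invariant distance on $\C^*$. For every finite
positive measure $\mu$ on $\C^*$ and $Y\ge1$ we have
\[\int_{|\chi|\le Y}\Big|\int\bar\chi\,d\mu\Big|^2d\chi\asymp
Y^2\,(\mu\times\mu)\{\operatorname{dist}(c,c')\le1/Y\}.\]
This follows by using Fej\'er kernels, because by Cauchy--Schwarz the right side
changes only by a bounded factor when $1/Y$ is multiplied by a constant. Take
$\mu=\phi(\log(|c|/R))\nu$. For $Y=R$ we find that the measure of the set of pairs
is $O(R^2)$. This measure decreases with $Y$, which gives the second assertion.
Summing over dyadic $R$ and rescaling gives the first bound in \eqref{1.1}, and
the second bound is a consequence of the first.
\end{proof}

By a \emph{window} we mean a smooth function $h=h_T$ with $0\le h\le1$, supported
in $[-2T,2T]$, with $h^{(l)}\ll_l(\log T/T)^l$ for all $l$. Put
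\[G_k(t)=h(t)T^{2it}C(k,1+it),\qquad
P(u)=\frac1{2\pi}\sum_{0<|k|\le T}\Big\|\int G_k(t)e^{iut}dt\Big\|^2,\]
with the Hilbert--Schmidt norm. Plancherel's theorem and unitarity give
\begin{equation}\label{1.2}
\int P(u)\,du\ll T^2,\qquad
\int uP(u)\,du=\sum_{0<|k|\le T}\int h^2\,(\tau_k-2m_k\log T)\,dt.
\end{equation}

\begin{lem}\label{l1.3}
For every window we have $\int_{-\infty}^0|u|P(u)\,du\ll T^2$.
\end{lem}

\begin{proof}
Let $g$ be a bounded function on $\R$ whose Fourier transform is supported in
$[u_0,\infty)$, and let $d\ge1$. Split $h$ into its frequencies below and above
$d$. We see that the Fourier transform of $hg$ has $L^2$-norm
$O_A(\|g\|_\infty(dT)^{-A})$ on $(-\infty,u_0-d]$, for every $A$.

Fix $i,j$, let $1\le R\le T$, and put
\[E(\chi)=\frac{\pi}{\sqrt{n_in_j}\,(it+|k|/2)}\sum_{e^l\le30R}D_{e^l}(\chi).\]
There are only $O(1)$ nonzero terms with $l<0$, and they are bounded. By Lemma
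\ref{l1.2}, $C_{ij}-E\ll\log T$. This difference continues to $\Re(s)\ge1$, and
its Dirichlet series has only terms with $|c|\ge3R$. So the Fourier transform of
$T^{2it}(C_{ij}-E)$ is supported in $u\ge2\log(3R/T)$. In the range
$u\le2\log(R/T)$ we may therefore replace $C_{ij}$ by $E$, with negligible error.

Split the range of $|\chi|$ dyadically. By Lemma \ref{l1.2}, the $L^2$-norm of
$D_{e^l}/|\chi|$ on $\{k\ne0,\ |\chi|\le3T\}$ is
$O(e^l\log^{1/2}(100T/e^l))$. Hence the squared norm of $E$ on this set is
$O(R^2\log(2T/R))$. This proves
\[\int_{-\infty}^{-r}P(u)\,du\ll(1+r)e^{-r}T^2,\qquad0\le r\le2\log T.\]
The Fourier transform of $T^{2it}C_{ij}$ itself is supported in
$u\ge2\log(c_0/T)$. So the range $u\le2\log(c_0/T)-1$ is negligible, and the
lemma follows.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{th0.1}:} Choose a window which is supported in
$[-T,T]$ and equals $1$ for $|t|\le T-T/\log T$. Since $\tau_k$ is bounded below
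and $\sum_{0<|k|\le T}m_k=2\kappa T+O(1)$, it follows from \eqref{1.2} and Lemma
\ref{l1.3} that
\begin{equation}\label{1.3}
M(T)-8\kappa T^2\log T\ge\int|u|P(u)\,du-O(T^2).
\end{equation}
Now apply Lemma \ref{l1.1}. \hfill$\Box$

\section{The summation formula}

From here until Proposition \ref{p4.2} we make the following assumption.
\begin{enumerate}
\item[(H)] $T$ runs through a sequence tending to infinity along which
$N(T)\le\frac{4\kappa}\pi T^2\log T+O(T^2)$.
\end{enumerate}
We have to show that $\Gamma$ is of congruence type. We fix a free ultrafilter on
the sequence, and all limits in $T$ are taken along it.

We first recall the inner product formula for incomplete Eisenstein series. For
$f$ on $\C^2$ and $\sigma$ on $\C^*$ put
\begin{gather*}
\cF f(x)=\int f(y)e([x,y])\,dy,\qquad
\tilde f(y,\chi)=\int_\C f(\theta y)\bar\chi(\theta)\,d\theta,\\
(\sigma\star f)(y)=\int_\C\sigma(\theta)f(\theta y)\,d\theta .
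\end{gather*}
Then $\cF$ is a unitary involution, and $\|f\|^2$ is a constant multiple of
$\int_{|y|=1}\int|\tilde f|^2d\chi\,dy$. The operator $\sigma\star$ multiplies
$\tilde f$ by $\int\sigma\chi\,d^*\theta$, where
$d^*\theta=|\theta|^{-2}d\theta$. Extend $C(k,s)$ by zeros to an $m\times m$
matrix, and let $\cS$ be the operator on $L^2(\C^2)^m$ which multiplies
$\tilde f$ by
\begin{equation}\label{2.1}
S(\chi)=(-i)^{|k|}\pi^{-2it}\,
\frac{\Gamma(1+|k|/2+it)}{\Gamma(1+|k|/2-it)}\,C(k,1+it).
\end{equation}
Let $\Pi$ be the projection which averages the $i$-th component over the $n_i$-th
roots of unity. For a vector $\Psi=(\Psi_i)$ of Schwartz functions put
\[\Theta\Psi(g)=\sum_{i=1}^mn_i^{-1/2}\sum_{v\in V_i}\Psi_i(gv),\qquad
g\in G/\Gamma.\]
For a suitable Haar measure one has
\begin{equation}\label{2.2}
\|\Theta\Psi\|^2=\langle(\Pi+\cS\cF)\Psi,\Psi\rangle+\sum_l\iint
\langle\rho_l\Psi(y),\Psi(x)\rangle\,|[x,y]|^{2s_l-4}dx\,dy .
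\end{equation}
Here the $s_l\in(1,2]$ are the poles of $C(0,s)$, and the $\rho_l$ are constant
matrices. The term with $s_l=2$ is the squared norm of the mean value of
$\Theta\Psi$.

This is the usual formula \cite{La} written on $\C^2$; compare \cite{BF},
\cite{KY}. To check the normalization, note that unfolding gives $\Pi$ plus the
kernel $(n_in_j)^{-1/2}\nu_{V_j,v_i}([x,y])$. One applies Mellin inversion, moves
the contour to $\Re(s)=1$, and uses Tate's integral
\[\int e(-\theta)\chi(\theta)\,d^*\theta
=(-i)^{|k|}\pi^{1-2it}\,\frac{\Gamma(|k|/2+it)}{\Gamma(|k|/2+1-it)} .\]
The formula extends from $C_c^\infty(\C^2\setminus0)$ to Schwartz functions by
dominated convergence. Indeed non-proportional vectors of $gV_i$ satisfy
$|[v,v']|\ge c_0$, so $gV_i$ has $O(R^4)$ points of norm at most $R$ for $R\ge1$,
uniformly in $g$. The operator $\cS\cF$ is self-adjoint, and by unitarity its
square is $\Pi$. Hence
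\begin{equation}\label{2.3}
(\Pi+\cS\cF)(\Psi-\cS\cF\Psi)=0 .
\end{equation}
This is the summation formula. We now show that under (H) it involves only
dilations of bounded size, up to a small error.

Let $h$ be the window used in \eqref{1.3}. Put $S_T(\chi)=h(t)S(\chi)$ for
$0<|k|\le T$, and $S_T(\chi)=0$ otherwise. Let $\sigma$ be the smooth matrix
function on $\C^*$ with $\int\sigma\chi\,d^*\theta=S_T(\chi)$. For $r\ge1$ fix a
smooth radial function $0\le\eta_r\le1$ which is $1$ for $|\log|\theta||\le r$ and
$0$ for $|\log|\theta||\ge r+1$. We claim that
\begin{equation}\label{2.4}
\int\|\sigma\|^2d^*\theta\ll T^2,\qquad
\int\|(1-\eta_r)\sigma\|^2d^*\theta\ll T^2/r .
\end{equation}
The first bound is Plancherel's theorem. By (H) and \eqref{1.3} we have
$\int|u|P\ll T^2$, and so
$\sum_k\int\|G_k(t+\delta)-G_k(t)\|^2dt\ll|\delta|T^2$. Now $S_T$ is $G_k$ times a
scalar of modulus one. By Stirling's formula the $t$-derivative of this scalar is
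$O(1+|\log(|\chi|/T)|)$, which has bounded mean square on $|\chi|\le3T$. So for
$|\delta|\le1$ the same estimate holds with $S_T$ in place of $G_k$. Averaging over
$|\delta|\le1/r$ gives the second bound.

We need some terminology. A \emph{test family} $\Phi=(\Phi_T)$ on $\C^2$ is a
uniformly bounded family of functions with spectrum in a fixed compact set $\Xi$.
Here the spectrum refers to the characters $x\mapsto e([\xi,x])$. Test families
$f$ on $\C$ are defined in the same way, using the characters $e(\theta c)$. For
$\psi\in C_c^\infty(\C^2\setminus0)$ we call the pair $(\psi,\Xi)$
\emph{admissible} if
\[|[\xi,x]|<1/10\qquad\text{for all }\xi\in\Xi,\ x\in\supp\psi .\]
We write $\psi_T(x)=\psi(x/T)$, and likewise on $\C$. Two elementary facts will be
used without comment. The Fourier transform of $\psi_T\Phi$ is rapidly decreasing,
in $T$ as well, outside any fixed neighbourhood of $\Xi$. Multiplication by
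$\psi_T$ commutes with convolution by a fixed Schwartz function up to a relative
error $O(1/T)$.

For a cusp vector $w$ let $\psi^w(c)\,dc$ be the image of $\psi\,dx$ under
$x\mapsto[w,x]$. Given $\omega\in C_c^\infty(\C^*)$, there is a $\psi$ with
$\psi^w=\omega$ and $[w,\supp\psi]\subset\supp\omega$ such that
\begin{equation}\label{2.5}
T^{-4}\sum_{v\in V}\psi_T(v)f([w,v])=T^{-2}\int\omega_Tf\,d\nu_{V,w}
\end{equation}
for all $f$, $V$ and $T$. To see this, write $x=c(w^*+zw)$ with $[w,w^*]=1$. Choose
$\phi_0\in C_c^\infty(\C)$ whose translates by $L_w$ have sum $1$, and take
$\psi(x)=\omega(c)|c|^{-2}\phi_0(z)/\covol(L_w)$.

By (E2) and \eqref{2.5}, the formulas
\[\int\psi\,B_V(\Phi)=\lim T^{-4}\sum_{v\in V}\psi_T(v)\Phi(v),\qquad
\int\omega\,b_{V,w}(f)=\lim T^{-2}\int\omega_Tf\,d\nu_{V,w}\]
define functions $B_V(\Phi)\in L^\infty(\C^2)$ and $b_{V,w}(f)\in L^\infty(\C)$ for
any bounded families $\Phi$ and $f$. Since the counting measure is positive, the
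matrix $\big(B_V(\Phi_l\bar\Phi_{l'})(x)\big)$ is positive semidefinite for almost
all $x$, for any finite set of families $\Phi_l$. In particular, for almost all $x$
and all scalars $\alpha_l$,
\begin{equation}\label{2.6}
\Big|\sum_l\alpha_lB_V(\Phi_l)(x)\Big|^2\le
d_V\sum_{l,l'}\alpha_l\bar\alpha_{l'}B_V(\Phi_l\bar\Phi_{l'})(x).
\end{equation}
We extend $d_V$, $\nu_{V,w}$, $B_V$ and $b_{V,w}$ linearly to finite real linear
combinations $\cD$ of orbits. Let $\cW\subset\bigcup V_i$ consist of one vector on
each line spanned by a cusp vector.

\begin{lem}\label{l2.1}
Let $V$ be an orbit. There are functions $H_{w,r}$ on $\C$, depending on
$w\in\cW$, $r\ge1$ and $T$, with $\|H_{w,r}\|_2\ll_rT$ and
$\hat H_{w,r}=\eta_r\hat H_{w,r'}$ for $r'\ge r+1$, such that the following holds.
If $(\psi,\Xi)$ is admissible, $\Phi$ has spectrum in $\Xi$ and $|\Phi|\le1$, then
\[\int\psi\,B_V(\Phi)=d_V\lim T^{-4}\!\int\psi_T\Phi
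+\sum_{w\in\cW}\lim T^{-4}\!\int\psi_T(x)\Phi(x)H_{w,r}([w,x])\,dx
+O_{\psi,\Xi}(r^{-1/2}).\]
Only finitely many terms of the sum are nonzero.
\end{lem}

\begin{proof}
Rescaling $x$ preserves admissibility, and \eqref{2.4} remains true for a fixed
dilate of $\eta_r$. So we may assume $V=V_j$. We may also assume that $\Xi=-\Xi$
and $0\in\Xi$. Choose a compact neighbourhood $\Omega\not\ni0$ of $\supp\psi$ and a
Schwartz function $p$ such that $\cF p$ has compact support, equals $1$ near $\Xi$,
and $|[\xi,x]|<1/10$ on $\supp\cF p\times\Omega$. Put $p_x(y)=p(y-x)$, so that
$\cF p_x(\xi)=e([\xi,x])\cF p(\xi)$. Let $P_x$ be the vector whose only nonzero
component is $\sqrt{n_j}\,p_x$, in position $j$. Put
\[\Psi_x=P_x-(\eta_r\sigma)\star\cF P_x,\qquad x\in T\Omega .\]
The second term has mean zero over the unit scalars, because $S_T$ vanishes for
$k=0$. So it does not contribute to the polar terms in \eqref{2.2}. A pole $s_l<2$
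contributes $O(T^{2s_l-4})$. By \eqref{2.2} and \eqref{2.3} we get, uniformly in
$x$,
\begin{equation}\label{2.7}
\|\Theta\Psi_x-d_V\|^2\le2\,\|\cS\cF P_x-(\eta_r\sigma)\star\cF P_x\|^2+o(1).
\end{equation}

To average this over $x$, consider
\[W(\chi)=T^{-4}\int_{T\Omega}\int_{|y|=1}\Big|\int_\C\cF p(\theta y)\,
\bar\chi(\theta)\,e(\theta[y,x])\,d\theta\Big|^2dy\,dx .\]
Plancherel's theorem in the variable $[y,x]$ gives $W(\chi)\ll T^{-2}$. On the
support of the integrand we have $|\theta[y,x]|<T/10$. Applying the $l$-th power of
the invariant Laplacian of $\C^*$, we find
\[\int(k^2+4t^2)^{2l}\,W(\chi)\,d\chi\le(C+o(1))(2\pi T/10)^{4l},\]
with $C$ independent of $l$. So the integral of $W$ over $k^2+4t^2\ge T^2$ tends to
$0$. The same is true of its integral over $\{k=0,\ |t|\le T\}$. Outside these two
sets $S=S_T$, and everywhere $S-S_T$ is bounded. Together with \eqref{2.4} and
$W\ll T^{-2}$, this shows that the average of \eqref{2.7} over $T\Omega$ is
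$O(1/r)+o(1)$.

Fix a small neighbourhood of the identity in $G$, depending only on $\psi$, $\Xi$,
$\Omega$ and $p$. It contains an element $g=g_T$ such that
\[T^{-4}\int_{\supp\psi_T}|\Theta\Psi_{gx}(g)-d_V|^2dx\ll1/r+o(1).\]
Explicitly,
\[\Theta\Psi_{gx}(g)=\sum_{v\in V}p(g(v-x))-\sum_{i=1}^m\sqrt{\frac{n_j}{n_i}}
\sum_{w\in V_i}\int(\eta_r\sigma_{ij})(\theta)\,\cF p(\theta gw)\,
e(\theta[w,x])\,d\theta .\]
Integrate this against $T^{-4}\psi_T\Phi$ and use Cauchy--Schwarz. We have
$\cF p(g\xi)=1$ for $\xi$ near $\Xi$. Hence the first sum gives
$\int\psi B_V(\Phi)$ in the limit. The second sum has $O_r(1)$ terms, and in each of
them the factor $\cF p(\theta gw)$ may be dropped. A term with large $|w|$ has limit
$0$ with or without this factor. Collecting proportional vectors, we obtain the
lemma with
\[H_{w,r}(c)=\sqrt{n_j/n_i}\sum_{\mu^{n_i}=1}\int(\eta_r\sigma_{ij})(\theta)\,
e(\theta\mu c)\,d\theta,\qquad w\in\cW\cap V_i.\qedhere\]
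\end{proof}

\begin{prop}\label{p2.2}
Let $\cD$ be a real linear combination of orbits.
\begin{enumerate}
\item[1)] Let $w$ be a cusp vector and $f$ a test family on $\C$ with spectrum in
$Z$. Then
\[B_\cD\big(f([w,\cdot])\big)(x)=b_{\cD,w}(f)([w,x])\]
for almost all $x$ which satisfy $|\theta[w,x]|<1/10$ for all $\theta\in Z$.
\item[2)] If $(\psi,\Xi)$ is admissible and $\Phi$ has spectrum in $\Xi$, then
\begin{equation}\label{2.8}
\begin{split}
\int\psi\,B_\cD(\Phi)&=d_\cD\lim T^{-4}\int\psi_T\Phi\\
&\quad+\lim_{r\to\infty}\sum_{w\in\cW}\lim T^{-4}\int\psi_T(x)\Phi(x)\,
(\nu_{\cD,w}*\check\eta_r)([w,x])\,dx .
\end{split}
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $\cD=V$ is an orbit and that $w\in\cW$.

1) Apply Lemma \ref{l2.1} to $\Phi=f([w,\cdot])$, with $\psi$ supported off the line
$\C w$. The spectrum of $\Phi$ lies on this line, so only the term of $w$ survives.
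Thus
\begin{equation}\label{2.9}
\int\psi\,B_V(\Phi)=\lim_{r\to\infty}\lim T^{-2}\int(\psi^w)_T\,f\,(d_V+H_{w,r})\,dc .
\end{equation}
The right side depends on $\psi$ only through $\psi^w$. Replacing $\psi$ by the
function in \eqref{2.5} with $\omega=\psi^w$, we see that it equals
$\int\psi^w\,b_{V,w}(f)$.

2) It suffices to show, for fixed $r$ and $w$, that $H_{w,r}$ may be replaced by
$\nu_{V,w}*\check\eta_r$ in Lemma \ref{l2.1}. By \eqref{1.1}, both functions have
$L^2$-norm $O_r(T)$ on discs of radius $O(T)$. So, up to an arbitrarily small error,
we may assume that $\supp\psi$ avoids $\C w$.

Let $F(c)\,dc$ be the image of $T^{-2}\psi_T\Phi\,dx$ under $x\mapsto[w,x]$. The
function $F$ is bounded and supported in $T[w,\supp\psi]$, and $\hat F$ is
negligible away from $\{\theta\colon\theta w\in\Xi\}$. Let $\eta'$ be a cut-off
function for a small neighbourhood of this set, and put
$f=F*\check\eta_r*\check\eta'$. Then $f$ is a test family whose spectrum avoids $0$,
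and it differs negligibly from $F*\check\eta_r$. Let $\omega$ be a cut-off function
for a small neighbourhood of $[w,\supp\psi]$. For all $r'\ge r+1$ we have
\[\lim T^{-2}\int FH_{w,r}=\lim T^{-2}\int\omega_Tf\,(d_V+H_{w,r'}).\]
Let $r'\to\infty$. By admissibility \eqref{2.9} applies, and the limit is
\[\lim T^{-2}\int\omega_Tf\,d\nu_{V,w}
=\lim T^{-2}\int F\cdot(\nu_{V,w}*\check\eta_r).\qedhere\]
\end{proof}

\section{Arithmeticity}

In this section we deduce from Proposition \ref{p2.2} that $\Gamma$ is arithmetic.

We say that an orbit $V$ \emph{has a peak} if there are a cusp vector $w$ and
numbers $\theta_T\to\theta\ne0$ such that $b_{V,w}(e(\theta_T\,\cdot))$ does not
vanish almost everywhere on $\{y\colon|\theta y|<1/10\}$. A test family $f$ on $\C$
is \emph{uniform} if $\sup|\widehat{\omega_Tf}|=o(T^2)$ for all
$\omega\in C_c^\infty(\C^*)$.

The following observation will be used twice. Let $w_0,w$ be cusp vectors with
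$c=[w_0,w]\ne0$. For $\ell\in L_{w_0}$ the vectors
\[w_\ell=u_{w_0}(\ell)w=w+\ell cw_0\]
lie in $\Gamma w$, and no two of them are proportional. We have
$[w_\ell,x]=[w,x]+\ell c[w_0,x]$. Since translation is continuous in $L^1$, we get:
\begin{enumerate}
\item[(U)] Let $Y\subset\C$ have positive measure and let $A\subset L_{w_0}$ be
finite. For all sufficiently small $y$, the line $[w_0,x]=y$ contains a set of
positive measure on which $[w_\ell,x]\in Y$ for all $\ell\in A$.
\end{enumerate}

\begin{lem}\label{l3.1}
Let $f$ be a test family with spectrum in a compact set $Z\subset\C^*$, and let $V$
be an orbit. Assume that $f$ is uniform, or that $V$ has no peak. Then for every cusp
vector $w$ we have $b_{V,w}(f)=0$ almost everywhere on
\[Y_0=\{y\ne0\colon|\theta y|<1/20\text{ for all }\theta\in Z\}.\]
\end{lem}

\begin{proof}
Let $w_1,w_2\in\Gamma w$ be non-proportional, let
$\omega_1,\omega_2\in C_c^\infty(Y_0)$, and put
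\[\Phi(x)=f([w_1,x])\bar f([w_2,x]),\qquad
\psi(x)=\omega_1([w_1,x])\,\omega_2([w_2,x]).\]
The spectrum of $\Phi$ is in $\Xi=Zw_1-Zw_2$, and $(\psi,\Xi)$ is admissible. We
claim that every term on the right of \eqref{2.8} vanishes.

The set $\Xi$ avoids the lines $\C w_1$ and $\C w_2$. This disposes of the first term
and of the terms of these two lines. Let $w'=\alpha_1w_1+\alpha_2w_2\in\cW$ with
$\alpha_1\alpha_2\ne0$. Choose $\omega_0\in C_c^\infty(\C^*)$, with
$0\le\omega_0\le1$ and support close to $[w',\supp\psi]$, which equals $1$ on this
set outside a small disc about $0$. Put
\[f_0=(\omega_0)_T\cdot(\nu_{V,w'}*\check\eta_r),\qquad
f_1=(\omega_1)_Tf,\qquad f_2=(\omega_2)_T\bar f .\]
By \eqref{1.1} the disc contributes arbitrarily little to the term of $w'$. The rest
is a constant multiple of the limit of
\[T^{-4}\iint f_1(c_1)f_2(c_2)f_0(\alpha_1c_1+\alpha_2c_2)\,dc_1dc_2
=T^{-4}\int\hat f_1(-\alpha_1\theta)\hat f_2(-\alpha_2\theta)\hat f_0(\theta)\,
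d\theta .\]
All three functions have $L^2$-norm $O(T)$. If $f$ is uniform, then
$\hat f_1=o(T^2)$, and the limit is $0$ by Cauchy--Schwarz. Suppose instead that $V$
has no peak. Only those $\theta$ matter for which $-\theta w'$ is close to $\Xi$. For
these we have $|\theta y|<1/10$ on $\supp\omega_0$, and therefore, uniformly,
\[\hat f_0(\theta)=\eta_r(\theta)\int(\omega_0)_T(c)\,e(-\theta c)\,d\nu_{V,w'}(c)
+O(T)=o(T^2).\]
Again the limit is $0$. This proves the claim. So $B_V(\Phi)=0$ at almost all $x$ for
which $[w_1,x]$ and $[w_2,x]$ lie in $Y_0$.

Now suppose that the lemma is false. After multiplying $f$ by a constant, we have
$|f|\le1$ and $\Re b_{V,w}(f)\ge\eps>0$ on a set $Y\subset Y_0$ of positive measure.
Apply (U) with a set $A$ of $J$ elements, and use \eqref{2.6} for the families
$f([w_\ell,\cdot])$, with all scalars equal to $1$. On a set of positive measure the
left side is at least $\eps^2J^2$, by Proposition \ref{p2.2}, 1). On the right side
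only the diagonal remains, so it is at most $d_V^2J$. For large $J$ this is a
contradiction.
\end{proof}

Call a linear combination $\cD$ of orbits \emph{flat} if
\[\lim T^{-2}\int\omega_T\,|\nu_{\cD,w}*\check\eta|\,dc=0\]
for all cusp vectors $w$, all real radial $\eta\in C_c^\infty(\C^*)$, and all
$0\le\omega\in C_c^\infty(\C^*)$ such that $|\theta y|<1/20$ on
$\supp\eta\times\supp\omega$. If $\cD$ is flat and the spectrum of $\Phi$ lies in the
ball of radius $R$, then
\begin{equation}\label{3.1}
\int\psi\,B_\cD(\Phi)=d_\cD\lim T^{-4}\int\psi_T\Phi
\qquad\text{if }\supp\psi\subset\{0<|x|<1/(60R)\}.
\end{equation}
Indeed, in the term of $w$ in \eqref{2.8} we may cut $\eta_r$ down to
$|\theta w|\le3R$, and a small disc about $c=0$ is handled by \eqref{1.1}.

We shall test \eqref{3.1} with the following function. Let $V_\delta$ be the
$\delta$-neighbourhood of an orbit $V$. Choose a Schwartz function $p\ge0$ with
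compact spectrum, such that $\int p=1$ and $\int_{|x|>\delta}p\le\delta$. Put
$\Phi^\delta=1_{V_\delta}*p$. Then
\begin{equation}\label{3.2}
0\le\Phi^\delta\le1,\qquad\Phi^\delta\ge1-\delta\ \text{ on }V,\qquad
\Phi^\delta\le\delta\ \text{ outside }V_{2\delta}.
\end{equation}

\begin{lem}\label{l3.2}
Every orbit has a peak.
\end{lem}

\begin{proof}
Suppose that $V$ has none. Given $w,\eta,\omega$ as above, apply Lemma \ref{l3.1} to
\[f=\big(\omega_T\operatorname{sgn}(\nu_{V,w}*\check\eta)\big)*\check\eta .\]
This family is negligible outside $T$ times any neighbourhood of $\supp\omega$, and
$\int f\,d\nu_{V,w}=\int\omega_T|\nu_{V,w}*\check\eta|$. So $V$ is flat. Now insert
$\Phi^\delta$ in \eqref{3.1}, with $\psi\ge0$ and $\int\psi=1$. The left side is at
least $(1-\delta)d_V$. By (E2) the set $V_{2\delta}$ has density $O(\delta^4)$, so
the right side is $O(\delta)$. This is impossible for small $\delta$.
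\end{proof}

Fix an orbit $V$ and a peak, given by $w_0$ and $\theta_T\to\theta$. We use
coordinates in which $w_0$ is the first basis vector. Then $c(\gamma)=[w_0,\gamma w_0]$
is the lower left entry of $\gamma$. Put $L=L_{w_0}$.

\begin{lem}\label{l3.3}
There are $J$ and $\eps_0>0$ with the following property. Every list of $J$ nonzero
numbers of the form $c(\gamma)$, $\gamma\in\Gamma$, has two members $c,c'$ such that
$cL+c'L$ is a lattice of covolume at least $\eps_0$.
\end{lem}

\begin{proof}
Let $\mathfrak Z\subset\C$ be the countable additive group generated by all the
$c(\gamma)L$. For $\zeta\in\mathfrak Z$ put
$\beta(\zeta,y)=b_{V,w_0}(e(\theta_T\zeta\,\cdot))(y)$. For almost all $y$ this is a
positive definite function of $\zeta$, with $\beta(0,y)=d_V$. Let $I_\delta(\zeta)$ be
the mean of $|\beta(\zeta,y)|^2$ over $\delta\le|y|\le2\delta$. Let $I$ be a pointwise
limit of the $I_\delta$ along a sequence $\delta\to0$. Then $I$ is nonnegative and
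positive definite, and $I(0)=d_V^2$.

We first show that
\begin{equation}\label{3.3}
\sum_{|\zeta|\le R}I(\zeta)\ll R^2,\qquad R\ge1 .
\end{equation}
Let $p\ge0$ be a function on $\C$ with integral $1$ and $\|p\|_2\ll R$, supported in a
disc about $0$ whose radius is a small multiple of $1/R$. Then
$|\hat p(-\theta\zeta)|\ge1/2$ for $|\zeta|\le R$. The function
$(\nu_{V,w_0}*p)(Ty)\,e(\theta_T\zeta Ty)$ of $y$ tends weakly to
$\hat p(-\theta\zeta)\beta(\zeta,y)$. For distinct $\zeta$ these exponentials are
asymptotically orthogonal with respect to any fixed weight. By Bessel's inequality and
the first bound in \eqref{1.1},
\[\sum_{|\zeta|\le R}\int_{|y|\le2\delta}|\beta(\zeta,y)|^2dy
\le4\lim T^{-2}\int_{|c|\le2\delta T}|\nu_{V,w_0}*p|^2dc\ll R^2\delta^2 .\]
This gives \eqref{3.3}.

By the definition of a peak, $|\beta(1,y)|\ge\eps>0$ on a subset $Y$ of positive
measure of $\{|\theta y|<1/10\}$, where $\beta(1,y)$ is defined by the same formula.
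Let $c=c(\gamma)\ne0$, and apply (U) to $w=\gamma w_0$ and a finite set $A\subset L$.
Use \eqref{2.6} for the families $e(\theta_T[w_\ell,\cdot])$, with suitable scalars of
modulus one. Since $w_\ell\in\Gamma w_0$ and $w_\ell-w_{\ell'}=(\ell-\ell')cw_0$,
Proposition \ref{p2.2}, 1) applies to both sides. For almost all small $y$ we obtain
\[\eps^2|A|^2\le d_V\sum_{\ell,\ell'\in A}|\beta((\ell-\ell')c,y)| .\]
By Cauchy--Schwarz it follows that
\begin{equation}\label{3.4}
|A|^{-2}\sum_{\ell,\ell'\in A}I((\ell-\ell')c)\ge\eps^4/d_V^2 .
\end{equation}

By Bochner's theorem, $I$ is the Fourier transform of a finite positive measure $\mu$
on the dual of the discrete group $\mathfrak Z$. The invariant mean of $I$ over a
subgroup $H$ equals $\mu(H^\perp)$. So \eqref{3.4} gives
$\mu((cL)^\perp)\ge\eps^4/d_V^2$ for all $c$. Hence there are $J$ and $\eps_1>0$ such
that among any $J$ of these sets, two meet in measure at least $\eps_1$. For the
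corresponding group $H=cL+c'L$ the mean of $I$ is at least $\eps_1$.

If $H$ had rank greater than $2$, a box of side $n$ in a basis of $H$ would contain at
least $n^3$ elements of size $O(n)$. This contradicts \eqref{3.3}. So $cL$ has finite
index in $H$, and $H$ is a lattice. Computing the mean over large discs, we get
$\covol(H)\gg\eps_1$ from \eqref{3.3}.
\end{proof}

\begin{prop}\label{p3.4}
Under the assumption {\rm(H)}, a conjugate of $\Gamma$ is commensurable with
$\SL(2,\cO_K)$ for an imaginary quadratic field $K$.
\end{prop}

\begin{proof}
Let $K=\{z\in\C\colon z\Q L\subset\Q L\}$. This is $\Q$ or an imaginary quadratic
field. If $cL+c'L$ is a lattice, then $c/c'\in K$. We have
\[c\big(\gamma\,u_{w_0}(\ell)\,\gamma'\big)=c(\gamma\gamma')+\ell\,c(\gamma)c(\gamma').\]
Let $c(\gamma)c(\gamma')\ne0$ and $0\ne\ell_0\in L$. Apply Lemma \ref{l3.3} to these
numbers, with $\ell$ running through large multiples of $\ell_0$. Two of them have
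their quotient in $K\setminus\{1\}$, and therefore
\begin{equation}\label{3.5}
c(\gamma\gamma')\in K\,\ell_0\,c(\gamma)c(\gamma').
\end{equation}
We can choose $\gamma,\gamma'$ with $c(\gamma\gamma')\ne0$, and $\ell_0$ is arbitrary.
So $L\subset K\ell_0$, and $K$ is imaginary quadratic.

Let $\gamma\in\Gamma$, $t=\tr\gamma$ and $c=c(\gamma)$. We claim that $t^2\in\cO_K$. If
$c=0$, then $t^2\in\{0,1,4\}$. So let $ct\ne0$. We have $c(\gamma^n)=cU_n(t)$, where
$U_0=0$, $U_1=1$ and $U_{n+1}=tU_n-U_{n-1}$. Taking $\gamma'=\gamma$ and
$\gamma'=\gamma^2$ in \eqref{3.5}, we get $t\in K\ell_0c$ and $t^2-1\in K\ell_0ct$.
Hence $t^2\in K$.

For odd $n$, $U_n$ is a monic integral polynomial of degree $(n-1)/2$ in $t^2$. For
distinct primes $n,n'$ the polynomials $U_n,U_{n'}$ generate the unit ideal of $\Z[t]$.
So for distinct odd primes, the fractional ideal $(U_n(t),U_{n'}(t))$ of $K$ is trivial
at every prime at which $t^2$ is integral. At every other prime its valuation is at most
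$-(n-1)/2$. If $t^2\notin\cO_K$, its norm tends to $0$ as $n,n'\to\infty$. So does the
covolume of $cU_n(t)L+cU_{n'}(t)L$, because $L$ is commensurable with $\cO_K\ell_0$.
This contradicts Lemma \ref{l3.3}, and the claim is proved.

Thus all traces are algebraic integers and the invariant trace field is $K$. The
proposition now follows from \cite[Theorems 8.3.2 and 8.2.3]{MR}.
\end{proof}

\section{Bianchi groups}

In this section we complete the proof of Theorem \ref{th0.2}. Let $\Gamma$ be
commensurable with $\SL(2,\cO_K)$. Every orbit is then contained in a finite union of
lattices of the form $\Lambda=\alpha\cO_K^2$, $\alpha\in\C^*$. The dual lattice
$\Lambda^*$ with respect to $e([\xi,x])$ has the same form. For two sequences in $\C^2$
we write $\xi\sim\xi'$ if
$\lim T\operatorname{dist}(\xi_T-\xi'_T,\Lambda^*)<\infty$. We call $\xi$
\emph{rational} for $\Lambda$ if $q\xi\sim0$ for some integer $q\ge1$.

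\begin{lem}\label{l4.1}
Let $H\subset\SL(2,\cO_K)$ have finite index and let $0\ne v\in\Lambda$. If $\xi$ is not
rational for $\Lambda$, then $B_{Hv}(e([\xi_T,\cdot]))=0$.
\end{lem}

\begin{proof}
Put $\beta_\xi=|B_{Hv}(e([\xi_T,\cdot]))|$. This function depends only on the class of
$\xi$, and $\beta_{\gamma\xi}(\gamma x)=\beta_\xi(x)$ for $\gamma\in H$. By the Poisson
formula for $\Lambda$, inequivalent sequences give characters which are asymptotically
orthogonal on $\Lambda$ for every weight $\psi_T$. Apply Bessel's inequality to the
characteristic function of $Hv\subset\Lambda$. It shows that $\sum\beta_\xi^2$, taken
over any countable set of distinct classes, is essentially bounded.

Let $H_\xi\subset H$ be the stabilizer of the class of $\xi$. If it had finite index, it
would contain nontrivial upper and lower unipotent matrices with entries in $\Z$, and
$\xi$ would be rational. So $G/H_\xi$ has infinite volume. Fix $x_0\neq0$. The function
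$g\mapsto\beta_\xi(g^{-1}x_0)$ is defined on $G/H_\xi$. It is square integrable, because
the sum of its squares over the fibres of $G/H_\xi\to G/H$ is bounded. It is also
invariant under the stabilizer of $x_0$, which is not compact. By the Howe--Moore theorem
\cite[Theorem 2.2.20]{Zi} it is constant, and hence zero.
\end{proof}

\begin{prop}\label{p4.2}
Under the assumption {\rm(H)}, the group $\Gamma$ is of congruence type.
\end{prop}

\begin{proof}
Put $\Delta_q=\bigcap_{\gamma\in\Gamma}\gamma\Gamma_K(q)\gamma^{-1}$. This is a finite
intersection, and $\Gamma\subset\C^*\GL(2,K)$. So $\Delta_q$ contains a principal
congruence subgroup, and it is normalized by $\Gamma$. The groups $\Gamma\Delta_q$ contain
$\Gamma$ with finite index. Their intersection $\bar\Gamma$ is one of them, so it is a
congruence group.

Suppose that $v'\in\bar\Gamma v\setminus\Gamma v$ for some cusp vector $v$. Put
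$V=\Gamma v$, $V'=\Gamma v'$ and
\[\cD=d_V^{-1}V-d_{V'}^{-1}V' .\]
Then $d_\cD=0$. Choose pairwise incommensurable lattices $\Lambda_l=\alpha_l\cO_K^2$,
finite in number, whose union contains $V\cup V'$.

We claim that $B_\cD(e([\xi_T,\cdot]))=0$ for every sequence $\xi$. Choose $q$ such that
$q\xi\sim0$ for each $\Lambda_l$ for which $\xi$ is rational. Replacing $v$ by a
$\Gamma$-translate, we may assume $v'\in\Delta_qv$. The subgroup $H=\Gamma\cap\Delta_q$ is
normal in $\Gamma$. Hence $\cD$ is the average, over $\gamma\in\Gamma/H$, of the difference
of the $H$-orbits $H\gamma v$ and $H\gamma v'$, each normalized to have density one. These
two orbits lie in the same $\Lambda_l$, and in the same class modulo $q\Lambda_l$. If $\xi$
is not rational for $\Lambda_l$, both contribute $0$ by Lemma \ref{l4.1}. If it is rational,
then on this class $e([\xi_T,x])$ is a constant times $e([\xi'_T,x/T])$ with $\xi'_T$
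bounded. So the two contributions cancel, by (E2) for the lattice $H$. This proves the claim.

Let $w,\eta,\omega$ be as in the definition of flatness. The measure $\nu_{\cD,w}$ is
supported on finitely many lattices in $\C$. Its atoms are bounded, since there are
$O(|c|^2)$ classes of vectors $x\in V\cup V'$ modulo $L_w$ with $[w,x]=c$. Therefore
\[f=\nu_{\cD,w}*\check\eta*\check\eta\]
is a test family. By the claim and \eqref{2.5} it is uniform. Apply Lemma \ref{l3.1} to $V$
and to $V'$. We get
\[\lim T^{-2}\int\omega_T\,|\nu_{\cD,w}*\check\eta|^2dc
=\lim T^{-2}\int\omega_Tf\,d\nu_{\cD,w}=0 .\]
So $\cD$ is flat.

Now insert the function $\Phi^\delta$ attached to $V$ in \eqref{3.1}, with $\psi\ge0$ and
$\int\psi=1$. The right side is $0$. By \eqref{3.2} the left side is at least
$1-2\delta-\eps(\delta)$, where $\eps(\delta)$ bounds the proportion of points of $V'$
lying in $V_{2\delta}$. We can take $\eps(\delta)\to0$ as $\delta\to0$, independently of
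$\psi$. Indeed $V$ and $V'$ are disjoint, and distinct points of one $\Lambda_l$ are
uniformly separated. For $l\ne l'$, Weyl's theorem shows that $\Lambda_l$ equidistributes in
an infinite compact subgroup of $\C^2/\Lambda_{l'}$. For small $\delta$ we have reached a
contradiction. So $\bar\Gamma$ and $\Gamma$ have the same orbits.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{th0.2}:} If the conclusion of 2) fails, then (H) holds for some
sequence. By Propositions \ref{p3.4} and \ref{p4.2}, $\Gamma$ is then of congruence type.
This proves 2).

For 1) choose a window $h$ which equals $1$ on $[-T,T]$, vanishes for $|t|\ge T+T/\log T$,
and is monotone in between. Since $\tau_k$ is bounded below, \eqref{1.2} gives
\[M(T)\le8\kappa T^2\log T+\int|u|P(u)\,du+O(T^2).\]
By Theorem \ref{th0.1} and Lemma \ref{l1.1}, it is enough to prove that
\begin{equation}\label{4.1}
\int|u|P(u)\,du\ll T^2 .
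\end{equation}

First let $\Gamma=\pm\Gamma_K(q)$. The Eisenstein series of weight $k$ are induced from a
bounded number of Hecke characters $\lambda$, of conductor dividing $q$ and infinity type
$(z/|z|)^{\pm k}$. The intertwining operator is a quotient of completed $L$-functions times
normalized local operators at the primes $\mathfrak p\mid q$; see \cite{GJ}, \cite{ES},
\cite{Re}. On vectors of level $q$ these local operators are unitary matrices of rational
functions of $N(\mathfrak p)^{-it}$, of bounded size and degree. The gamma factors cancel
against those in \eqref{2.1}. So the determinant of the $m_k\times m_k$ block of $S(k,t)$ has
the form
\[A_k^{it}\,R_k(t)\prod_\lambda\frac{L(1-it,\bar\lambda)}{L(1+it,\lambda)} .\]
Here $\log A_k$ and the number of factors are bounded. The function $R_k$ has modulus one
and is a product of such rational functions. For $0<|k|\le T$ and $|t|\le2T$ we have the
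standard bound $\arg L(1+it,\lambda)\ll\log T$. Hence the argument of the determinant changes
by $O(T)$ over any subinterval of $[-2T,2T]$. By \eqref{2.1} and Stirling's formula, the
derivative of this argument is $-\tau_k+2m_k\log|\chi|+O(1)$. It follows from \eqref{1.2}
that $\int uP\ll T^2$. Together with Lemma \ref{l1.3} this gives \eqref{4.1}.

Finally let $\Gamma$ be any group of congruence type. After conjugation, each $V_j$ is a
finite union of orbits of some $\Gamma'=\pm\Gamma_K(q)$. The measure $\nu_{V_j,v_i}$ is the
same whether it is formed with $\Gamma$ or with $\Gamma'$. So each entry of $C(k,1+it)$ is a
fixed finite linear combination of terms $\bar\chi(\alpha)C'_{ll'}(k,1+it)$, where
$\alpha\in\C^*$ and $C'$ is the scattering matrix of $\Gamma'$. The factor
$\bar\chi(\alpha)$ only translates the variable $u$ by a constant. Thus \eqref{4.1} for
$\Gamma$ follows from \eqref{4.1} and \eqref{1.2} for $\Gamma'$. \hfill$\Box$

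\end{document}
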